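# The Lavrentiev phenomenon for continuous deformations in three-dimensional elasticity

Claude

*Autonomous unpublished manuscript*

**Abstract.** For the stored-energy function $|A|^p+(\det A)^{-s}$ with $p>3$, all deformations of finite energy are continuous. It is proved that if $1\le s<p/(p-3)$ then every smooth or convex body admits a smooth boundary displacement for which the minimum energy is strictly less than the infimum over Lipschitz deformations. The same holds for a large class of Ogden materials. This answers a question of Ball for the pure displacement problem. The minimizers are neither Lipschitz nor injective, and piecewise affine finite elements do not converge to the minimum energy.

**Keywords:** Lavrentiev phenomenon, polyconvexity, linking number, $p$-harmonic function

## 1 Introduction

We show that the Lavrentiev phenomenon occurs for standard homogeneous isotropic materials, under growth conditions that exclude cavitation, when a smooth displacement is prescribed on the whole boundary.

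Let $M^{3\times3}_+$ be the set of real $3\times 3$ matrices with positive determinant. Write $|A|$ for the Euclidean norm and $\|A\|$ for the largest singular value of $A$. Let $\psi:M^{3\times3}_+\to[0,\infty)$ be continuous, and put $\psi(A)=\infty$ if $\det A\le0$. A *diffeomorphism* is $C^\infty$ and orientation-preserving unless otherwise stated. For a bounded domain $\Omega\subset\mathbb R^3$ and a diffeomorphism $\bar y$ of $\mathbb R^3$, set
$$I(y)=\int_\Omega\psi(Dy)\,dx,\qquad \mathcal A=\{y\in W^{1,1}(\Omega;\mathbb R^3): I(y)<\infty,\ y=\bar y\text{ on }\partial\Omega\}.$$
Under hypothesis (2) below, each $y\in\mathcal A$ is continuous on $\bar\Omega$. Let $\mathcal A_{\rm reg}$ consist of those $y\in\mathcal A$ which either are injective on $\bar\Omega$ or satisfy
$$\int_\Omega\frac{|Dy|^2+|\operatorname{cof}Dy|^2}{\det Dy}\,dx<\infty.\tag{1}$$

**Theorem 1.** *Let $p>3$, $0\le q<p$ and $0<s<p/(p-3)$. Suppose that for some $c_0,C>0$ and all $A\in M^{3\times3}_+$*
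$$c_0\|A\|^p-C\le\psi(A)\le c_0|A|^p+C\big(|A|^q+|\operatorname{cof}A|^{p/2}+(\det A)^{p/3}+(\det A)^{-s}\big).\tag{2}$$
*Let $\Omega\subset\mathbb R^3$ be any bounded domain that is convex or of class $C^2$. Then there is a diffeomorphism $\bar y$ of $\mathbb R^3$ such that*

*(i) $\inf_{\mathcal A}I<\inf_{\mathcal A_{\rm reg}}I<\infty$,*

*(ii) no minimizer of $I$ in $\mathcal A$ is a uniform limit of elements of $\mathcal A_{\rm reg}$.*

*If also $\psi(A)\ge c(\det A)^{-1}-C$ for some $c>0$, then*
$$\inf_{\mathcal A}I<\inf_{\mathcal A\cap W^{1,\infty}}I<\infty.\tag{3}$$

The simplest case is the following.

**Corollary 1.** *Let $\psi(A)=|A|^p+(\det A)^{-s}$ with $p>3$ and $1\le s<p/(p-3)$, and let $\Omega$ be a ball. Then (3) holds for some diffeomorphism $\bar y$.*

The starting point for this work is the study by Ball and Horner [7] of how a polyconvex energy can blow up as $\det A\to0+$. Their frame-indifferent example is $|A|^2/\det A$. The integrand in (1) is their convex extension of the indicator function of the origin, evaluated at the minors of $Dy$. We show that its integrability places a topological restriction on $y$. If $\psi$ controls $1/\det A$, then Lipschitz maps of finite energy obey this restriction, while other maps of finite energy can lower the energy by violating it.

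Ball [6, Problem 4] asked whether the Lavrentiev phenomenon can occur in elastostatics when the growth conditions force all finite-energy deformations to be continuous. Without such conditions it can be caused by cavitation [5]. The recent neo-Hookean example of Barchiesi, Henao, Mora-Corral and Rodiac [9] also lies outside the continuous regime.

Within that regime, Foss, Hrusa and Mizel [12] gave planar examples, with a specially chosen energy and sliding boundary conditions that force a singularity at a boundary point. The example of Almi, Krömer and Molchanova [1] relies on self-contact of a free boundary. In Theorem 1 there is no free boundary, the data are smooth, and the material and the body are given in advance. Consequences for minimizers and their computation are given in Section 3.

## 2 Proof of Theorem 1

Call a continuous function $v:\mathbb R^3\to\mathbb R$ *linked* if there are simple closed polygons $\Gamma_+,\Gamma_-$ with nonzero linking number such that $v>0$ on $\Gamma_+$ and $v<0$ on $\Gamma_-$.

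We first show that the third component of a map in $\mathcal A_{\rm reg}$ is never linked (Proposition 1), whereas that of a map of finite energy can be (Proposition 2). We then find scalar boundary data for which all near-minimizers of $\int|\nabla v|^p$ are linked (Proposition 3). A large stretch in the third direction reduces the elastic problem to this scalar one.

**Proposition 1.** *Let $y\in W^{1,p}_{\rm loc}(\mathbb R^3;\mathbb R^3)$, $p>3$, satisfy $\det Dy>0$ a.e. and agree with a diffeomorphism of $\mathbb R^3$ outside a bounded set. If $y$ is injective, or if the integrand in (1) is locally integrable, then $y_3$ is not linked.*

*Proof.* Let $\pm y_3>0$ on $\Gamma_\pm$. If $y$ is injective then it is a homeomorphism of $\mathbb R^3$, and so preserves linking numbers up to sign. The curves $y(\Gamma_\pm)$ are separated by a plane, so the linking number is zero.

Consider the second case. By [4, Theorem 1], applied on large balls, almost every point has exactly one preimage under $y$, and the change of variables formula holds. Since $\det Dy>0$ a.e., preimages of null sets are null.

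Mollify the unit tangent measures of $\Gamma_\pm$ at a small scale. This gives smooth divergence-free fields $b_\pm$ with compact support in $\{\pm y_3>0\}$. Let $\alpha$ be a smooth field with $\operatorname{curl}\alpha=b_-$. By Gauss's formula the linking number is $\int\alpha\cdot b_+\,dx$. Define almost everywhere
$$\hat\alpha=(Dy^{-T}\alpha)\circ y^{-1},\qquad \hat b=\Big(\frac{Dy\,b_+}{\det Dy}\Big)\circ y^{-1}.$$
Changing variables and using the hypothesis, we obtain $\hat\alpha,\hat b\in L^2_{\rm loc}$ and
$$\int\hat\alpha\cdot\hat b=\int\alpha\cdot b_+ .\tag{4}$$

The field $\hat b$ has compact support in the open upper half-space $\mathbb H$. It is divergence-free, because $\int\hat b\cdot\nabla\phi=\int b_+\cdot\nabla(\phi\circ y)=0$ for smooth $\phi$.

For $X\in C_0^\infty(\mathbb H;\mathbb R^3)$ the identity
$$\operatorname{curl}\big(Dy^TX(y)\big)=(\operatorname{cof}Dy)^T(\operatorname{curl}X)(y)$$
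holds in distributions, as is seen by mollifying $y$. Hence
$$\int\hat\alpha\cdot\operatorname{curl}X=\int\alpha\cdot(\operatorname{cof}Dy)^T(\operatorname{curl}X)(y)=\int b_-\cdot Dy^TX(y)=0 .$$
Thus $\hat\alpha$ is the gradient in $\mathbb H$ of a function in $W^{1,2}_{\rm loc}(\mathbb H)$, and the left-hand side of (4) vanishes. ∎

From now on we identify $\mathbb R^3$ with $\mathbb C\times\mathbb R$. Fix a smooth $\chi:\mathbb C\to[0,1]$ with compact support in the open unit disc and with $\chi(w)=1$ for $|w|\le\frac12$.

The next lemma coils a segment into a curve of von Koch type. It will be used to increase a Jacobian that is too small.

**Lemma 1.** *Let $\ell>0$ and $0<\gamma_1<\gamma_2<\frac13$. For each $\varepsilon\in(0,1)$ there is a sequence of diffeomorphisms $K_j=K_j(w,t)$ of $\mathbb C\times\mathbb R$, equal to the identity outside $\{|w|\le\varepsilon,\ |t|\le\ell+2\}$, such that*

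*(i) $\|DK_j\|\le C(1+|w|^{-\gamma_2})$, with $C$ independent of $j$ and $\varepsilon$,*

*(ii) near each point with $w\ne0$ the sequence is eventually constant, and for some $c=c(\varepsilon)>0$ its limit $K$ satisfies*
$$\det DK\ge c,\qquad \det DK\ge c|w|^{-3\gamma_1}\ \text{ if }|t|\le\ell+1 .$$

*Proof.* Fix $\gamma\in(\gamma_1,\gamma_2)$. Take $M>4$ so large that $\Lambda=M^\gamma$ satisfies
$$4\Lambda^2\le M,\qquad 4\Lambda\le M^{\gamma_2},\qquad \Lambda^3\ge4M^{3\gamma_1}.$$
The map $w=w_1+iw_2\mapsto(\frac12+\Lambda w_1)e^{i\Lambda^2w_2}$ is an orientation-preserving embedding of $\{|w|\le1/M\}$ into the open unit disc. By the disc theorem [13, Chapter 8, Theorem 3.1] it is the restriction of $\Theta_1$, where $(\Theta_\tau)_{0\le\tau\le1}$ is a smooth isotopy of $\mathbb C$, compactly supported in the unit disc, with $\Theta_0={\rm id}$.

Given a smooth $\tau:\mathbb R\to[0,1]$ with $|\tau'|\le1/(2\Lambda)$, put $F^\tau=T\circ\Theta\circ S\circ T^{-1}$, where
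$$T(w,t)=(e^{i\Lambda t}w,t),\quad \Theta(w,t)=(\Theta_{\tau(t)}(w),t),\quad S(w,t)=\big(w,\,t-\Lambda\tau(t)\chi(w)w_2\big).$$
Then $F^\tau$ is a diffeomorphism, with a bi-Lipschitz constant independent of $\tau$. It is the identity where $|w|\ge1$ or $\tau(t)=0$.

If $|w|\le1/M$ and $\tau=1$ on $[t-1,t+1]$, then
$$T\circ\Theta\circ S(w,t)=\big((\tfrac12+\Lambda w_1)e^{i\Lambda t},\ t-\Lambda w_2\big).$$
The derivative of this map has norm at most $2\Lambda$ and determinant $\Lambda^3(\frac12+\Lambda w_1)\ge\Lambda^3/4$. Also $T^{-1}$ preserves $|w|$, $t$ and volume, and $\|DT^{-1}\|\le2$ for $|w|\le 1/M$. So at such points
$$\|DF^\tau\|\le M^{\gamma_2},\qquad\det DF^\tau\ge M^{3\gamma_1}.\tag{5}$$

Let $Z_j=\{|w|\le M^{-j},\ |t|\le\ell+1+2^{-j}\}$. Since $2^{-j}M^j\to\infty$, for large $j$ we can choose $\tau_j$ so that $F_j(x)=M^{-j}F^{\tau_j}(M^jx)$ is the identity outside $Z_j$ and satisfies the bounds (5) on $Z_{j+1}$. In particular $F_j(Z_j)=Z_j$. Take $j_0$ large, with $M^{-j_0}\le\varepsilon$, and put
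$$K_j=F_{j_0}\circ F_{j_0+1}\circ\dots\circ F_j .$$

At a point of $Z_n\setminus Z_{n+1}$ with $n\ge j_0$, the factors of index greater than $n$ are locally the identity. Each factor of index less than $n$ is evaluated where (5) holds. Therefore
$$\|DK_j\|\le CM^{\gamma_2n},\qquad \det DK\ge C^{-1}M^{3\gamma_1(n-j_0)}.$$
At such a point $|w|\le M^{-n}$, and $|w|>M^{-n-1}$ if $|t|\le\ell+1$. Outside $Z_{j_0}$ every $K_j$ is the identity. This proves (i) and (ii). ∎

Define $Q(\omega)=\omega^2/|\omega|$ for $\omega\in\mathbb C\setminus\{0\}$, and $Q(0)=0$. Then $Q$ has Jacobian 2, and it maps each closed quadrant onto a closed half-plane in a bi-Lipschitz way. Fix a smooth $\zeta:[0,\infty)\to[0,1]$ with $\zeta=0$ on $[0,1]$, $\zeta=1$ on $[4,\infty)$ and $|\zeta'|\le\frac12$.

The function $V$ below has a saddle, with value $g(z)$, in each horizontal plane. If $g$ is not monotone then some level surfaces of $V$ have handles. We flatten each such surface by collapsing a graph in it to a point.

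**Proposition 2.** *Let $p>3$, $0<s<p/(p-3)$, $\ell>0$ and $m\ge\ell+2$. Let $f,g:\mathbb R\to\mathbb R$ be smooth, with $g(z)=z$ for $|z|\ge\ell$, and with*
$$|g(z)|\le|z|,\qquad |f(z)-g(z)|\le m,\qquad |f(z)-z|\le m$$
*for all $z$. Put*
$$V(\omega,z)=\operatorname{Re}Q(\omega)+g(z)+\zeta(|\omega|/m)\big(f(z)-g(z)\big).$$
*Then there are maps $Y^\varepsilon\in W^{1,p}_{\rm loc}(\mathbb R^3;\mathbb R^3)$ and diffeomorphisms $\bar Y^\varepsilon$ of $\mathbb R^3$ such that*

*(i) $Y^\varepsilon=\bar Y^\varepsilon$ outside $Z=\{|\omega|\le4m,\ |z|\le\ell+3\}$,*

*(ii) $\det DY^\varepsilon>0$ a.e. and $(\det DY^\varepsilon)^{-s}\in L^1_{\rm loc}$,*

*(iii) $Y^\varepsilon_3\to V$ uniformly on $\mathbb R^3$ and in $W^{1,p}_{\rm loc}$ as $\varepsilon\to0$.*

*Proof.* We begin with a Lipschitz map. Write $Q(\omega)=a+i\sigma$ and $t=V(\omega,z)$. Since $|\omega|=|a+i\sigma|$, $t$ is a smooth function of $(a,\sigma,z)$, and $\frac12\le\partial_at\le\frac32$. So $(t,\sigma,z)$ can be used as coordinates over each quadrant. On $\{\sigma=0\}$ the numbers $a$ and $t-g(z)$ have the same sign. Set
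$$\mu=\min\big\{1,\ \max(|\sigma|,\ |z|-\ell,\ |t|-\ell)\big\},\qquad k=(t-z)\mu+i\sigma .$$
For $\omega$ in a closed quadrant, let $W$ be the point of the same quadrant with $Q(W)=k$.

These definitions agree where quadrants meet. This is clear if $k=0$. If $\sigma=0$ and $k\neq0$, then either $|z|\ge\ell$, so that $g(z)=z$, or $|t|>\ell\ge|z|\ge|g(z)|$. In both cases $t-z$ and $t-g(z)$ have the same sign. Hence so do $k$ and $a$, and $W=(k/a)\omega$ whichever quadrant is used. Thus
$$Y^0=(W,t)$$
is locally Lipschitz on $\mathbb R^3$.

In the coordinates $(t,\sigma,z)$, the derivative $\partial_z\mu$ can be nonzero only where $|z|\ge|t|$, and there it has the sign of $z$. So $(t-z)\partial_z\mu\le0$, and $-\partial_z\operatorname{Re}k\ge\mu$ a.e. The Jacobians of $Q$ and its inverse cancel, so that
$$\det DY^0=\partial_at\,(-\partial_z\operatorname{Re}k)\ge\tfrac12\mu\quad\text{a.e.}\tag{6}$$

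We next identify $Y^0$ outside $Z$. On the set
$$N=\{|\sigma|\le1,\ |t|\le\ell+2,\ |z|\le\ell+3\}$$
we have $|\omega|\le|t|+|g|+m+1\le4m$, so $N\subset Z$. Outside $N$ we have $\mu=1$, and $Y^0$ takes no value in $\{(w,t):|w|\le1,\ |t|\le\ell+2\}$.

For each $z$, the map $\xi\mapsto\xi+\zeta(|\xi|/m)(f(z)-z)$ is a diffeomorphism of $\mathbb C$ that preserves imaginary parts and is the identity near $0$. It lifts under the covering $Q$ to a diffeomorphism $\bar W(\cdot,z)$ that preserves quadrants, is the identity near $0$, and depends smoothly on $z$. Outside $Z$, either $g(z)=z$ or $\zeta(|\omega|/m)=1$. Hence
$$Y^0=\big(\bar W,\ z+\operatorname{Re}Q(\bar W)\big)\quad\text{outside }Z.\tag{7}$$

Now we improve (6). Since $s(1-3/p)<1$, we can choose $0<\gamma_1<\gamma_2<1/p$ with $s(1-3\gamma_1)<1$. Let $K_j$ be given by Lemma 1. The locally Lipschitz maps $K_j\circ Y^0$ equal $Y^0$ outside $N$. Since $|W|=|k|\ge|\sigma|$,
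$$|D(K_j\circ Y^0)|\le C|\sigma|^{-\gamma_2}\quad\text{a.e. in }N,\tag{8}$$
uniformly in $j$ and $\varepsilon$.

The function $|\sigma|^{-\beta}$ is locally integrable for $\beta<1$, so the right-hand side of (8) is in $L^p(N)$. By dominated convergence, $K_j\circ Y^0$ converges in $W^{1,p}_{\rm loc}$ to a map $\tilde Y^\varepsilon$, which equals $K\circ Y^0$ where $\sigma\ne0$. For the same reason $\tilde Y^\varepsilon-Y^0\to0$ in $W^{1,p}(\mathbb R^3)$, and hence uniformly, as $\varepsilon\to0$.

Where $\mu<1$ we have $|t|,|z|\le\ell+1$ and $|W|\le C\mu$. So (6) and Lemma 1(ii) give, for some $c=c(\varepsilon)>0$,
$$\det D\tilde Y^\varepsilon\ge c\,\mu^{1-3\gamma_1}\ge c\min(1,|\sigma|)^{1-3\gamma_1}\quad\text{a.e.}$$
Thus $\tilde Y^\varepsilon$ satisfies (ii) and (iii).

It remains to smooth (7) at $\bar W=0$. Let $Y^\varepsilon$ be $\tilde Y^\varepsilon$ followed by the shear
$$(w,t)\mapsto\big(w,\ t-\chi(w/\delta)\operatorname{Re}Q(w)\big).$$
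This shear preserves volume, moves points by at most $\delta$, and is Lipschitz uniformly in $\delta$. It is the identity for $|w|\ge\delta$, and the preimage of $\{w=0\}$ under $\tilde Y^\varepsilon$ is null. So (ii) and (iii) persist if $\delta=\delta(\varepsilon)$ is small enough. By (7), assertion (i) holds with the diffeomorphism
$$\bar Y^\varepsilon=\big(\bar W,\ z+(1-\chi(\bar W/\delta))\operatorname{Re}Q(\bar W)\big).\qquad ∎$$

To make such maps energetically favourable we need a $p$-harmonic function whose saddle value decreases with height. We construct one by the hodograph method (compare [2]). Write $x=(x',z)\in\mathbb R^2\times\mathbb R$.

**Lemma 2.** *Let $p>2$. There is a smooth $H:\mathbb R^2\to\mathbb R$ such that $u(x)=H(x')-z$ satisfies $\operatorname{div}(|\nabla u|^{p-2}\nabla u)=0$, and $\nabla H$ is an orientation-reversing diffeomorphism of $\mathbb R^2$ preserving each coordinate axis. Writing $\nabla H(x')=\rho(\cos\theta,\sin\theta)$, we have*
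$$H=P(\rho)\cos2\theta,\qquad |x'|\le\frac{4R(\rho)}{\rho},\qquad|\nabla_{x'}P(\rho)|\le C\rho,\tag{9}$$
*where $P$ and $R$ are smooth functions such that, for $\rho>0$,*
$$P'>0,\qquad \rho^2\le R\le P,\qquad 2\le\rho R'/R\le4 .\tag{10}$$

*Proof.* Let $\kappa(\rho)=1+(p-2)\rho^2/(1+\rho^2)$. By the method of Frobenius, the equation
$$R''+\kappa\Big(\frac{R'}\rho-\frac{4R}{\rho^2}\Big)=0\tag{11}$$
has an even analytic solution $R=\rho^2+O(\rho^4)$. While $R>0$, the function $n=\rho R'/R$ satisfies
$$\rho n'=n-n^2+\kappa(4-n),\qquad n(0)=2.$$
For $\rho>0$ we have $1<\kappa<p-1$. So the right-hand side is positive for $0\le n\le2$, and it is negative at the root $n_*\in(2,4)$ of $n-n^2+(p-1)(4-n)=0$. It follows that $2\le n\le n_*$ and $R\ge\rho^2$ for all $\rho>0$.

Put $P=\rho R'-R=(n-1)R$. Then $P'=\rho R''=\kappa(4-n)R/\rho>0$, which proves (10).

Let $G(\xi)=R(\rho)\cos2\theta$ for $\xi=\rho(\cos\theta,\sin\theta)$. This function is smooth on $\mathbb R^2$. In the polar frame,
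$$\nabla G=\frac R\rho\begin{pmatrix}n\cos2\theta\\-2\sin2\theta\end{pmatrix},\qquad D^2G=\frac R{\rho^2}\begin{pmatrix}\kappa(4-n)\cos2\theta&-2(n-1)\sin2\theta\\-2(n-1)\sin2\theta&-(4-n)\cos2\theta\end{pmatrix}.$$
Hence $\det D^2G<0$ everywhere and $\|(D^2G)^{-1}\|\le C\rho^2/R$. Also $|\nabla G|\ge2\rho$. So $\nabla G$ is a proper local diffeomorphism of $\mathbb R^2$, and therefore a global one. It reverses orientation and preserves the axes.

Define $H(x')=\xi\cdot x'-G(\xi)$, where $x'=\nabla G(\xi)$. Then $\nabla H=\xi$ and $D^2H=(D^2G)^{-1}$, and (9) follows. In the polar frame, the equation for $u$ reads $\kappa(D^2H)_{11}+(D^2H)_{22}=0$. This holds by the formula for $D^2G$. ∎

Choose a smooth $\tilde P$ with $\tilde P'>0$ that is a multiple of $\rho$ near $0$ and equals $P$ for $\rho\ge1$. Then
$$\Psi(x')=\tilde P(\rho)e^{-i\theta},\qquad\Phi(x)=(\Psi(x'),z)$$
are diffeomorphisms, and $\operatorname{Re}Q(\Psi)=\tilde P(\rho)\cos2\theta$. In particular $\operatorname{Re}Q(\Psi)=H$ where $\rho\ge1$.

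We now position the body. After a rigid motion and a dilation we may assume that, for some $C_0$ and all $x$ with $|x'|$ sufficiently small,
$$|z|<1-C_0|x'|\ \Rightarrow\ x\in\Omega,\qquad |z|>1+C_0|x'|\ \Rightarrow\ x\notin\bar\Omega.\tag{12}$$
If $\Omega$ is convex, any line through an interior point will serve as the $z$-axis. If $\Omega$ is of class $C^2$, take a point of $\bar\Omega$ farthest from the origin. The boundary is uniformly convex near this point. A tangent line there, moved slightly inwards, meets $\bar\Omega$ in a single segment and crosses $\partial\Omega$ transversally.

The hypothesis (2) is invariant under $A\mapsto AO$ for $O\in SO(3)$, and the rescaling $y\mapsto Ly(\cdot/L)$ multiplies energies by $L^3$. So it suffices to prove Theorem 1 for $\Omega_L=L\Omega$, with one value of $L$.

**Proposition 3.** *Let $p>3$ and let (12) hold. For large $L$ there are $\ell,m,f,g$ as in Proposition 2 such that $\Phi^{-1}(Z)\subset\Omega_L$ and $v^*=V\circ\Phi$ has the following property. If $v\in W^{1,p}_{\rm loc}(\mathbb R^3)$, $v=v^*$ outside $\Omega_L$, and*
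$$\int_{\Omega_L}|\nabla v|^p\,dx\le\int_{\Omega_L}|\nabla v^*|^p\,dx+1,\tag{13}$$
*then $v+\phi$ is linked for every continuous $\phi$ with $|\phi|\le1$.*

*Proof.* Constants in this proof do not depend on $L$. Fix $d>1$ with $\bar\Omega\subset B(0,d)$. Define $m$, $\rho_0$ and $r$ by
$$m=4dL,\qquad R(\rho_0)=L,\qquad r=4L/\rho_0 .$$
As $L\to\infty$ we have $\rho_0\to\infty$, $r\ge4\rho_0\to\infty$ and $r/L\to0$. From (9) and (10),
$$|\Psi(x')|\le4m\ \Rightarrow\ \rho\le C_1\rho_0\ \text{ and }\ |x'|\le C_1r,\tag{14}$$
$$|x'|\ge r\ \Rightarrow\ \rho\ge\rho_0(|x'|/r)^{1/3}\ \text{ and }\ P(\rho)\ge L|x'|/r .\tag{15}$$

Put $\ell=L-C_2r$ with $C_2=C_0C_1+1$. By (12) and (14), for large $L$ we have $\Phi^{-1}(Z)\subset\Omega_L$. Moreover, every point of $\Omega_L$ with $|\Psi|\le4m$ has $|z|\le L+C_2r$.

Let $\vartheta:\mathbb R\to[-1,1]$ be smooth, equal to $-1$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. The functions
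$$g(z)=z\,\vartheta\Big(\frac{|z|-\ell}r\Big),\qquad f(z)=z\,\vartheta\Big(\frac{|z|}{dL}-2\Big)$$
satisfy the hypotheses of Proposition 2.

We measure energies relative to $u$, by setting
$$E(v)=\int_{\Omega_L}\Big(|\nabla v|^p-|\nabla u|^p-p|\nabla u|^{p-2}\nabla u\cdot\nabla(v-u)\Big)dx .$$
Since $p\ge2$, the integrand is bounded above and below by positive multiples of
$$|\nabla u|^{p-2}|\nabla(v-u)|^2+|\nabla(v-u)|^p.\tag{16}$$

In $\Omega_L$ we have
$$v^*-u=(\tilde P-P)(\rho)\cos2\theta+\big(1-\zeta(|\Psi|/m)\big)\big(g(z)+z\big).$$
The first term is a fixed Lipschitz function of $x'$ with compact support. The second vanishes unless $|\Psi|\le4m$ and $\ell-r\le|z|\le L+C_2r$. By (9) and (14), this set has volume at most $Cr^3$, and on it both $|\nabla u|$ and the gradient of the second term are at most $C\rho_0$. Therefore $E(v^*)\le C(L+\rho_0^pr^3)$.

Since $u$ is $p$-harmonic and $v-v^*\in W^{1,p}_0(\Omega_L)$, (13) gives
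$$E(v)\le E(v^*)+1\le C(L+\rho_0^pr^3).\tag{17}$$

If $L/4\le|z|\le L/2$ and $x\notin\Omega_L$, then $v(x)=v^*(x)=u(x)$. So by (16), (17) and Fubini's theorem there are heights $z_-\in[-L/2,-L/4]$ and $z_+\in[L/4,L/2]$ at which $w=(v-u)(\cdot,z_\pm)$ belongs to $W^{1,p}(\mathbb R^2)$, has compact support, and satisfies
$$\int_{\mathbb R^2}\big(\rho^{p-2}|\nabla w|^2+|\nabla w|^p\big)dx'\le\eta\,\rho_0^pr^2,\qquad\eta=C\Big(\frac1{\rho_0^pr^2}+\frac rL\Big).\tag{18}$$
Note that $\eta\to0$ as $L\to\infty$.

Let $\bar w$ be the mean of $w$ over the circle $|x'|=r$. Integrating along rays, and using the Cauchy–Schwarz inequality and (15), we find that
$$|\bar w|\le\int_{|x'|>r}\frac{|\nabla w|}{|x'|}\,dx'\le(\eta\rho_0^pr^2)^{1/2}\Big(\int_{|x'|>r}\frac{\rho^{2-p}}{|x'|^2}\,dx'\Big)^{1/2}\le C\eta^{1/2}L .$$
By Morrey's inequality in the plane,
$$|w(x')-\bar w|\le C(\eta\rho_0^pr^2)^{1/p}(r+|x'|)^{1-2/p}.$$
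Together these give
$$|w(x')|\le C\eta^{1/p}L\,(1+|x'|/r).\tag{19}$$

On the line $\{x_2=0,\ z=z_-\}$ we have $u=P(\rho)-z_-\ge\frac18L(1+|x'|/r)$, by (15). So for large $L$, (19) shows that $v>1$ on this line. In the same way $v<-1$ on the line $\{x_1=0,\ z=z_+\}$.

Let $\Gamma_+$ and $\Gamma_-$ be, respectively, the boundaries of the rectangles
$$\{x_2=0,\ |x_1|\le L',\ z_-\le z\le2dL\},\qquad\{x_1=0,\ |x_2|\le L',\ -2dL\le z\le z_+\},$$
where $L'$ is large. One side of each lies on a line just considered. The other three sides lie outside $\Omega_L$, where $v=v^*$. On the horizontal one $v^*=\pm(\tilde P+2dL)$. On the vertical ones $v^*=\pm P+f(z)$, with $|f|\le2dL$. So $\pm v>1$ on $\Gamma_\pm$ if $L'$ is large enough.

The polygon $\Gamma_+$ meets the second rectangle only at $(0,0,z_-)$, where it crosses transversally. The linking number is therefore $\pm1$. ∎

**Completion of the proof of Theorem 1.** Fix $L$ as in Proposition 3 and write $\Omega$ for $\Omega_L$. Let $\|\cdot\|_p$ be the norm of $L^p(\Omega)$. Put $B=\|\nabla v^*\|_p$, and define $\delta>0$ by $(B+3\delta)^p=B^p+1$.

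By Proposition 2 we can fix $\varepsilon$ so that $y^*=Y^\varepsilon\circ\Phi$ and $\phi=y_3^*-v^*$ satisfy
$$\sup_{\mathbb R^3}|\phi|\le\tfrac12,\qquad\|\nabla\phi\|_p\le\tfrac12\delta.$$
For $\lambda>1$ set
$$U_\lambda=\operatorname{diag}(\lambda^{-1/2},\lambda^{-1/2},\lambda),\qquad\bar y=U_\lambda(\bar Y^\varepsilon\circ\Phi).$$
Then $\bar y$ is a diffeomorphism, and $U_\lambda y^*=\bar y$ outside a compact subset of $\Omega$.

We have $\det U_\lambda=1$ and $\|\operatorname{cof}U_\lambda\|=\lambda^{1/2}$. So the upper bound in (2) and Proposition 2(ii) show that $U_\lambda y^*\in\mathcal A$, and that
$$\limsup_{\lambda\to\infty}\lambda^{-p}I(U_\lambda y^*)\le c_0\|\nabla y^*_3\|_p^p\le c_0(B+\delta)^p.$$
The lower bound in (2) gives $I(y)\ge c_0\|\nabla y_3\|_p^p-C|\Omega|$ for every $y$. Hence we can fix $\lambda$ so large that
$$I(y)\le\inf_{\mathcal A}I+1\tag{20}$$
implies $\|\nabla y_3\|_p\le\lambda(B+2\delta)$. We deduce the following.

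$(*)$ *Suppose that $y\in W^{1,p}_{\rm loc}(\mathbb R^3;\mathbb R^3)$ satisfies (20), and that $y=\bar y+e$ outside $\Omega$, where $\|e\|_{W^{1,\infty}(\mathbb R^3)}$ is sufficiently small. Then $y_3$ is linked.*

Indeed, $v=\lambda^{-1}(y_3-e_3)-\phi$ equals $v^*$ outside $\Omega$, and $\|\nabla v\|_p\le B+3\delta$. Since $|\lambda^{-1}y_3-v|\le1$, Proposition 3 applies.

Now extend each $y\in\mathcal A$ to $\mathbb R^3$ by $\bar y$. If $y$ is injective on $\bar\Omega$, then its extension is injective too. To see this, note that $y(\Omega)$ is open by invariance of domain and does not meet $\bar y(\partial\Omega)$. Nor can it meet the open set $\bar y(\mathbb R^3\setminus\bar\Omega)$, since almost every point has only one preimage.

By Proposition 1, then, $y_3$ is not linked for any $y\in\mathcal A_{\rm reg}$. So $(*)$, with $e=0$, gives
$$\inf_{\mathcal A_{\rm reg}}I\ge\inf_{\mathcal A}I+1.$$
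As $\bar y\in\mathcal A_{\rm reg}$, this proves (i).

Being linked is stable under small uniform perturbations, so $(*)$ also gives (ii). Finally, if $\psi(A)\ge c(\det A)^{-1}-C$, then every Lipschitz $y\in\mathcal A$ satisfies (1), and (3) follows from (i). ∎

**Remark 1.** The bound $s<p/(p-3)$ in Proposition 2 is sharp. Suppose that $y\in W^{1,p}_{\rm loc}$ and $(\det Dy)^{-s}\in L^1_{\rm loc}$, with $3/p+1/s\le1$. Define conjugate exponents $\beta,\beta'$ by $1/\beta'=(1/p+1/s)/(1+1/s)$. By Hölder's inequality, both
$$|Dy|^{2\beta}(\det Dy)^{1-\beta}\quad\text{and}\quad|Dy|^{\beta'}(\det Dy)^{1-\beta'}$$
are locally integrable. So in the proof of Proposition 1 we have $\hat\alpha\in L^\beta_{\rm loc}$ and $\hat b\in L^{\beta'}$, and the same argument shows that $y_3$ is not linked.

**Remark 2.** If $s<1$, then (6) shows that Lemma 1 is not needed, and $y^*$ can be taken to be Lipschitz. In that case the gap in Theorem 1(i) is already achieved by a Lipschitz map. This is why our proof of (3) needs the extra lower bound on $\psi$.

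**Remark 3.** The idea of collapsing a family of graphs with loops goes back to Bing [10]. Kangasniemi and Onninen [14] realized Bing's example as a Sobolev map of finite distortion, and used push-forwards of differential forms to restrict the homology of fibres. Proposition 1 is in the same spirit. Interlocked rings were used by Briane, Milton and Nesi [11] to force degeneracy of solutions of three-dimensional conductivity problems.

**Remark 4.** Theorem 1 leaves open whether (3) can hold for $|A|^p+(\det A)^{-s}$ when $s\ge p/(p-3)$. It also leaves open whether there can be a gap between homeomorphisms of finite energy and diffeomorphisms. The corresponding question of approximation in the $W^{1,p}$ norm is the Ball–Evans problem, whose solution for $p>2$ is announced in [16].

## 3 Polyconvex materials

Suppose that $\psi$ satisfies (2), that $\psi(A)\to\infty$ as $\det A\to0+$, and that $\psi(A)$ is a convex function of $(A,\operatorname{cof}A,\det A)$ on $M^{3\times3}\times M^{3\times3}\times(0,\infty)$. This is the weaker of the two polyconvexity conditions compared in [7]. Then $I$ attains its minimum on $\mathcal A$ by [3, 8], and every element of $\mathcal A$ is injective almost everywhere by [4]. The next result shows that these minimizers can nevertheless be singular, and out of reach of the standard finite element method.

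**Theorem 2.** *Let $\psi$ be as above, and let $\Omega$ and $\bar y$ be as in the proof of Theorem 1.*

*(i) No minimizer of $I$ in $\mathcal A$ is injective on $\bar\Omega$. If $\psi(A)\ge c(\det A)^{-1}-C$ for some $c>0$, then no minimizer is Lipschitz.*

*(ii) Suppose that $\Omega$ is a convex polyhedron, with a shape-regular family of tetrahedral meshes of size $h\to0$. Let $\mathcal A_h$ be the set of continuous piecewise affine maps that agree with $\bar y$ at the boundary nodes. Then*
$$\liminf_{h\to0}\ \inf_{\mathcal A_h}I>\min_{\mathcal A}I .$$

*Proof.* Part (i) follows from Theorem 1.

For (ii), the difference between the nodal interpolant of $\bar y$ and $\bar y$ tends to zero in $W^{1,\infty}(\Omega)$. Extend this difference to a map $e_h$, supported in a fixed ball, with $e_h\to0$ in $W^{1,\infty}(\mathbb R^3)$.

Given $y\in\mathcal A_h$ of finite energy, extend it by $\bar y+e_h$. For small $h$ the extension is locally Lipschitz, and its Jacobian is locally bounded away from zero. By Proposition 1 its third component is not linked. So by $(*)$ it violates (20). ∎

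**Example 1.** The function
$$\psi(A)=|A|^4+\frac{12}{\det A}-21$$
is analytic on $M^{3\times3}_+$, polyconvex, frame-indifferent and isotropic. We have $|A|^4\ge9(\det A)^{4/3}$, with equality only for multiples of rotations. Hence $\psi\ge0$, and $\psi$ vanishes exactly on $SO(3)$. It satisfies (2) with $p=4$ and $s=1$. So (3) holds for this material, with suitable smooth boundary data, on every convex or $C^2$ body.

**Example 2.** Let $v_1,v_2,v_3$ be the singular values of $A$, and consider the compressible Ogden material
$$\psi(A)=\sum_ia_i\big(v_1^{\alpha_i}+v_2^{\alpha_i}+v_3^{\alpha_i}\big)+\sum_jb_j\big((v_1v_2)^{\beta_j}+(v_2v_3)^{\beta_j}+(v_3v_1)^{\beta_j}\big)+\varphi(\det A).$$
Here the sums are finite, $a_i,b_j>0$, and $\varphi\ge0$ is convex with $\varphi(\delta)\to\infty$ as $\delta\to0+$. Assume that
$$p=\alpha_1>\alpha_2>\dots\ge1,\qquad p>3,\qquad 1\le\beta_j\le p/2,$$
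and that $\varphi(\delta)\le C(\delta^{-s}+\delta^{p/3})$ for some $0<s<p/(p-3)$.

Since $\|A\|^p\le v_1^p+v_2^p+v_3^p\le|A|^p$, hypothesis (2) holds, and Theorems 1 and 2 apply. The gap (3) holds if also $\varphi(\delta)\ge c\delta^{-1}-C$. The exponents $\alpha_1=5$, $\alpha_2=1.3$, $\beta_1=2$, which correspond to Ogden's fit for rubber [15], are covered for every $s<5/2$.
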